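\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coroalph}[theoalph]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\Fpt}{\F_p(\!(t)\!)}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Wandering components of prescribed diameter]{Wandering Fatou components of prescribed diameter over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $r>0$, we construct a polynomial with coefficients in $\Q_p$ having a wandering Fatou component that is a disk of diameter $r$. The same holds over every non-Archimedean local field. This strengthens Rivera-Letelier's theorem on irrational Fatou components and disproves the $p$-adic no wandering domains conjecture. In residue characteristic zero, every diameter occurs when the ground field is spherically complete.
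\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be an algebraically closed field, complete for a nontrivial ultrametric norm $|\cdot|$, and let $p\ge0$ be its residue characteristic. The disk $\{z\in K: |z-x|<r\}$ has diameter $r$. It is called \emph{rational} when $r\in|K^\times|$ and \emph{irrational} when $r\notin|K^\times|$, and so are its images by M\"obius transformations.

A rational map over $K$ of degree at least two acts on the Berkovich projective line, and we identify each component of its Fatou set with its trace on $\mathbb{P}^1(K)$. Such a component is \emph{wandering} if its iterates are pairwise distinct. A wandering component is \emph{nontrivial} if none of its points is asymptotic to a periodic orbit of the Berkovich line. Our general reference is \cite{Ben19}.

The first Fatou components that are irrational disks were found by Rivera-Letelier \cite{Riv25}. For $p>0$, he computed the diameters of a family of wandering components of polynomials. He obtained a Cantor set of values, and deduced that no proper divisible subgroup of $\R_{>0}$ containing $|K^\times|$ contains all of them. He also found a polynomial with a nontrivial wandering component that is a rational disk. Our first result contains both statements, and it reaches fields of residue characteristic zero.

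\begin{theoalph}[Prescribed Diameter]\label{t:A}
Suppose that $p>0$ or that $K$ is spherically complete. Then, for every $r>0$, some polynomial with coefficients in $K$ has a nontrivial wandering Fatou component that is a disk of diameter $r$.
\end{theoalph}

Some hypothesis on $K$ is needed: Trucco showed that no polynomial over the completed field of complex Puiseux series has a nontrivial wandering component \cite[Corollary~B]{Tru14}.

When $p>0$, the coefficients can be taken in a locally compact field.

\begin{theoalph}[Wandering Domains over Local Fields]\label{t:B}
Let $k$ be a non-Archimedean local field contained in $K$. Then, for every $r>0$, some polynomial with coefficients in $k$ has a nontrivial wandering Fatou component that is a disk of diameter $r$. Its degree can be bounded in terms of $p$ alone.
\end{theoalph}

The \emph{no wandering domains conjecture} of Benedetto and Rivera-Letelier asserts that a rational map whose coefficients are algebraic over $\Q_p$ has no wandering Fatou component, see \cite{Ben00,Riv03} and \cite[\S1.1]{Riv05}. Theorem~\ref{t:B} shows that it is false for every prime $p$, already for polynomials over $\Q_p$. It also answers, for every local field, Question~1 in the introduction of \cite{Ben05}, which asks whether wandering domains exist over locally compact fields. Combined with the results of that paper, it settles the existence of irrational components over discretely valued fields.

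\begin{coroalph}\label{c:C}
Suppose that $K$ is the completed algebraic closure of a complete discretely valued field $k$. Then some rational map over $k$ has a Fatou component that is an irrational disk if and only if $p>0$.
\end{coroalph}

The conjecture was modeled on Sullivan's theorem for complex rational maps \cite{Sul85}. Benedetto proved it for maps whose Julia set has no recurrent critical point that is \emph{wild}, that is, of local degree divisible by $p$ \cite{Ben00}. Rivera-Letelier then showed that such critical points do occur over $\Q_p$ \cite{Riv05}. Nontrivial wandering components were first constructed by Benedetto \cite{Ben02,Ben06}, and later by Fern\'andez Lamilla \cite{Fer05} and Nopal-Coello \cite{Nop24}. In Benedetto's examples, and in those of \cite{Riv25}, the orbit visits infinitely many circles whose radii converge to a positive limit, which cannot happen in a local field. Trucco obtained examples without wild ramification from Fibonacci combinatorics \cite{Tru15}. See \cite[\S17]{BIJ19} for a survey.

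Our polynomials over local fields have very large degree, and their coefficients are obtained by a limiting process. We do not know whether they can be taken in a number field.

\subsection{Strategy and organization}
Section~\ref{s:main} reduces the results above to the Main Theorem, which treats $\Q_p$ and $\Fpt$, and to a proposition on residue characteristic zero. Section~\ref{s:prelim} gives a criterion for a ball to have exactly the expected diameter, and a way of prescribing a polynomial on finitely many balls.

The main case is that of $\Q_p$. In Section~\ref{s:realization} we construct a polynomial with a critical point whose local degree $d$ is a power of $p$, and whose return maps look the same at all the scales $|d|^n$. One return map is close to $z^d$. The others are nearly affine, have slopes of our choice, and are defined near the $(d-1)$-th roots of unity. At these points $z^d$ contracts by $|d|$, which exactly compensates for the change of scale, so the affine maps reproduce themselves. We solve the renormalization equations backwards. In that direction no $d$-th root is extracted, so the parameters stay in a fixed local field. In Section~\ref{s:diameter} a ball descends through the scales. It meets the wild ramification locus at each stage, and an auxiliary orbit chooses the slope that brings it to the next one. These choices are the digits of an expansion of the logarithm of the diameter.

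Section~\ref{s:charp} treats $\Fpt$, where the Frobenius map replaces renormalization, and Section~\ref{s:tame} treats residue characteristic zero.

Several ideas are borrowed. Gaining contraction from wild ramification is due to Benedetto \cite{Ben02}. Proving that a ball is maximal by amplifying any excess of its diameter at each wild passage is due to Rivera-Letelier \cite{Riv25}. The renormalization is a variant of the Fibonacci renormalization \cite{LM93}, and Section~\ref{s:tame} varies the combinatorics of \cite{BH92,Tru15}. Runge approximation is a classical source of wandering domains of entire functions \cite{EL87}.

\section{Main Theorem}\label{s:main}
Write $B(x,\rho):=\{z\in K:|z-x|\le\rho\}$. For a polynomial $P$ of degree at least two, $\cK(P)$ is the set of points of $K$ with bounded orbit. All other orbits tend to infinity. As in \cite{Riv25}, the ball $B(x,r)$ is a \emph{component of $\cK(P)$} if it is contained in $\cK(P)$ and no ball $B(x,r')$ with $r'>r$ is.

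\begin{maintheo}
Suppose $p>0$, and let $k\subset K$ be $\Q_p$ or $\Fpt$. There is an integer $D$, depending only on $p$, with the following property. For every $r>0$ there are a polynomial $P\in k[z]$ of degree at most $D$, a wild critical point $c$ in the Julia set of $P$, and a component $B(x,r)$ of $\cK(P)$, such that a sequence of iterates of $B(x,r)$ converges to $c$. The point $c$ is recurrent if $k=\Q_p$ and nonrecurrent if $k=\Fpt$.
\end{maintheo}

In particular, the theorem of \cite{Ben00} recalled above does not extend to characteristic $p$ as stated. The counterpart for $p=0$ is the following.

\begin{prop}\label{p:tame}
Suppose that $p=0$ and that $K$ is spherically complete. Let $A\in K$ satisfy $|A|>1$, and let $0<r\le|A|^{-2}$. Then there is $\lambda\in B(0,1)$ such that, for $f(z):=\lambda+Az^3(1-z)$, the ball $B(0,r)$ is a component of $\cK(f)$. Moreover, there is a sequence $(r_n)$ strictly decreasing to $r$ such that each circle $\{|z|=r_n\}$ contains an iterate of $B(0,r)$.
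\end{prop}

\begin{lemm}\label{l:fatou}
Let $B(x,r)$ be a component of $\cK(P)$. Then the open Berkovich disk $\mathsf D$ with center $x$ and diameter $r$ is a Fatou component of $P$. If there is a nonperiodic point $\zeta$ of the Berkovich Julia set on which the orbit of every point of $\mathsf D$ accumulates, then $\mathsf D$ is wandering and nontrivial.
\end{lemm}

\begin{proof}
The Julia set is the boundary of the Berkovich filled Julia set. The disk $\mathsf D$ is in the interior of the latter, and hence in the Fatou set. For $r'>r$ the Berkovich point of $B(x,r')$ escapes to infinity, so the only boundary point of $\mathsf D$ is in the Julia set. Thus $\mathsf D$ is a Fatou component.

If $\mathsf D$ were preperiodic, then $\zeta$ would be the boundary point of a periodic disk. If a point of $\mathsf D$ were asymptotic to a periodic orbit, then $\zeta$ would belong to that orbit. In both cases $\zeta$ would be periodic.
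\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:A} and~\ref{t:B} from the Main Theorem and Proposition~\ref{p:tame}]
A critical point in the Julia set is not periodic, and every local field contains $\Q_p$ or $\Fpt$. So Theorem~\ref{t:B} follows from the Main Theorem and Lemma~\ref{l:fatou} with $\zeta=c$. If $p>0$, then $K$ contains a local field, and Theorem~\ref{t:A} follows.

If $p=0$, let $\zeta$ be the Berkovich point of the ball $B(0,r)$ in Proposition~\ref{p:tame}. It is in the Julia set, and it is not periodic because its orbit meets infinitely many of the circles $\{|z|=r_n\}$. These circles converge to $\zeta$, so Lemma~\ref{l:fatou} applies. Conjugating by homotheties yields every diameter.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:C}]
If $p>0$, then $k$ contains a local field and $|K^\times|$ is countable, so Theorem~\ref{t:B} applies. Suppose $p=0$. If a Fatou component is an irrational disk, then so are its iterates, because rational maps preserve the type of Berkovich points. No periodic component is an irrational disk \cite{Riv03,Ben19}. On the other hand, every wandering component of a rational map over $k$ has an iterate that is a rational disk \cite[Theorem~B]{Ben05}.
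\end{proof}

\section{Preliminaries}\label{s:prelim}
\subsection{Images of balls}
A nonconstant power series $\sum_i c_i(z-x)^i$ converging on $B(x,\rho)$ maps this ball onto $B(c_0,\max_{i\ge1}|c_i|\rho^i)$. The image does not change if one adds a series whose supremum is smaller than the radius of the image.

For $\varepsilon'<1$, an analytic map $H$ has \emph{slope $\theta$ up to $\varepsilon'$} on a ball if, for all $z$ and $z'$ in that ball,
\[
|H(z)-H(z')-\theta(z-z')|\le\varepsilon'|\theta(z-z')|.
\]
Once a number $\varepsilon\in(0,1]$ is fixed, we write
\[
\langle x,\delta\rangle:=B(x+\delta,\varepsilon|\delta|)\subseteq B(x,|\delta|).
\]
If $H$ has slope $\theta\ne0$ up to $\varepsilon'\le\varepsilon$ on $B(x,|\delta|)$, then it multiplies distances by $|\theta|$, and
\begin{equation}\label{e:transport}
H(\langle x,\delta\rangle)=\langle H(x),\theta\delta\rangle .
\end{equation}

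\begin{lemm}\label{l:criterion}
Let $P$ be a polynomial, let $c\in K$ be in its Julia set, and let $(x_j)_{j\ge0}$ be a sequence in $K\setminus\{c\}$ converging to $c$. Let $0<\lambda<1<q$, and let $R_j$ and $s_j$ be positive numbers satisfying $R_{j+1}=q(R_j-s_j)$ and $R_j/q^j\to0$. Put $B_j(R):=B(x_j,|x_j-c|\lambda^R)$. Suppose that for each $j$ there is $k_j\ge1$ such that
\begin{equation}\label{e:criterion}
P^{k_j}(B_j(R))=B_{j+1}(q(R-s_j))\quad\text{for every }R\in[s_j,R_j].
\end{equation}
Then $B_0(R_0)$ is a component of $\cK(P)$, and a sequence of its iterates converges to $c$.
\end{lemm}

\begin{proof}
The balls $B_j(R_j)$ are iterates of $B_0(R_0)$ and converge to $c$, so $B_0(R_0)\subseteq\cK(P)$. Given $R<R_0$, put $R_j':=R_j-q^j(R_0-R)$. Then $R_{j+1}'=q(R_j'-s_j)$ and $R_j'\to-\infty$. Let $j$ be the least index with $R_j'\le s_j$. By \eqref{e:criterion}, the ball $B_j(R_j')$ is an iterate of $B_0(R)$. It contains $B_j(s_j)$, whose iterate $B_{j+1}(0)$ contains $c$. So $B_0(R)$ meets the Julia set, and is therefore not contained in $\cK(P)$.
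\end{proof}

\subsection{Lipschitz families}\label{ss:families}
Let $L\subset K$ be a local field, with ring of integers $\cO$ and uniformizer $\varpi$. Our parameter space $U$ is a finite power of $\cO$, with the maximum norm. Denote by $\cO\langle z\rangle$ the ring of power series over $\cO$ that converge on $B(0,1)$, with the Gauss norm. Let $\cA$ be the ring of $1$-Lipschitz maps $U\to\cO\langle z\rangle$, and $\cA_0$ the subring of those that do not depend on $z$.

\emph{For $\epsilon\in L$, the symbol $O(\epsilon)$ stands for an element of $\epsilon\cA$.} It thus bounds both the size of a term and its Lipschitz constant with respect to the parameter. When the parameter and $z$ have been fixed, it just stands for an element of $B(0,|\epsilon|)$.

The ring $\cA$ is closed under uniform limits, under composition and differentiation in $z$, under division by $z$ of elements vanishing at $z=0$, and under $1$-Lipschitz changes of parameter. The set $1+\varpi\cA$ is a multiplicative group, and
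\[
g(x+s)=g(x)+g'(x)s+s^2O(1)\quad\text{for all }g,x,s\in\cA .
\]
If $|\epsilon|<1$, then a series $z+z^2O(\epsilon)$ is an isometry of $B(0,1)$ and, by the contraction principle, its inverse has the same form.

\begin{lemm}\label{l:fixed}
If $\Phi_0\colon U\to U$ and $\Phi_1\colon U\times U\to U$ are $1$-Lipschitz, then the equation $u=\Phi_0(\wh u)+\varpi\Phi_1(u,\wh u)$ has a unique solution $u=\phi(\wh u)$, and $\phi$ is $1$-Lipschitz.
\end{lemm}

\begin{proof}
The right side is a contraction in $u$. For two values of $\wh u$ at distance $\rho$, the distance $\rho'$ between the solutions satisfies $\rho'\le\max\{\rho,|\varpi|\rho'\}$, so $\rho'\le\rho$.
\end{proof}

The next lemma is a version of Runge's theorem, with parameters and Galois descent.

\begin{lemm}\label{l:runge}
Suppose that $L$ is a finite Galois extension of a local field $k$. For $i$ in a finite set, let $b_i\in L$ and $\rho_i\in L^\times$ be such that the balls $B(\sigma b_i,|\rho_i|)$, indexed by the pairs $(\sigma,i)$ with $\sigma\in\Gal(L/k)$, are pairwise disjoint. Let $a_i\in b_i+\rho_i\cA_0$, and let $g_i$ be a polynomial with coefficients in $L\cdot\cA_0$. Then, for all $\epsilon\in L^\times$ and $M\ge1$, there is a family $(P_u)_{u\in U}$ in $k[z]$, of bounded degree, such that for every $i$,
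\[
P_u(a_i+\rho_iz)=g_i(z)+z^MO(\epsilon).
\]
\end{lemm}

\begin{proof}
Each $\sigma$ is an isometry of $L$, so it preserves $\cA$ when acting on coefficients. Add to the data all their conjugates $(\sigma b_i,\sigma\rho_i,\sigma a_i)$ with $\sigma\ne1$, and set $g_l:=0$ for each new index $l$. By disjointness, $a_j-a_l=(b_j-b_l)(1+O(\varpi))$ for $j\ne l$. Fix $i$ and consider
\[
\chi_i(Z):=\prod_{j\ne i}\Bigl(\frac{Z-a_j}{a_i-a_j}\Bigr)^{n_j}.
\]
At $Z=a_i+\rho_iz$, each fraction is $1+zO(\varpi)$. At $Z=a_l+\rho_lz$ with $l\ne i$, the fraction of index $l$ is $zO(\varpi)$. Any other fraction, of index $j$, is $O((b_l-b_j)/(b_i-b_j))$, which is $O(1)$ unless $|b_i-b_j|<|b_i-b_l|$. So, choosing the exponents $n_l\ge1$ in order of increasing $|b_i-b_l|$, we can arrange that $\chi_i(a_l+\rho_lz)=zO(\varpi)$ for every $l\ne i$.

The polynomial $\chi_{i,n}:=1-(1-\chi_i^n)^n$ is then $1+z^nO(\varpi^n)$ at $a_i+\rho_iz$, and $z^nO(\varpi^n)$ at $a_l+\rho_lz$ for $l\ne i$. For large $n$, the polynomial
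\[
Q(Z):=\sum_ig_i\Bigl(\frac{Z-a_i}{\rho_i}\Bigr)\chi_{i,n}(Z)
\]
therefore satisfies $Q(a_l+\rho_lz)=g_l(z)+z^MO(\epsilon)$ for every index $l$, old or new. Take $P_u:=\sum_\sigma\sigma Q$. For $\sigma\ne1$ and an old index $i$, the term $(\sigma Q)(a_i+\rho_iz)$ is the conjugate by $\sigma$ of $Q(\sigma^{-1}a_i+(\sigma^{-1}\rho_i)z)$, so it is $z^MO(\epsilon)$.
\end{proof}

\section{Realization of renormalizations}\label{s:realization}
In this section and the next, $K$ contains $\Q_p$. Put $d:=p^{13}$ and let $\Omega$ be the set of $(d-1)$-th roots of unity. Distinct elements of $\Omega$ are at distance $1$. Fix $\omega_*\in\Omega\setminus\{1\}$ and put $\Omega':=\Omega\setminus\{1,\omega_*\}$. Let $L\subset K$ be a finite Galois extension of $\Q_p$ containing $\Omega$, and fix \emph{slopes} $\theta_\omega\in L$ satisfying
\[
\theta_1=d^{1-d},\qquad\theta_{\omega_*}=d^2,\qquad|p|^2\le|\theta_\omega|\le|p|^{-2}\quad\text{for }\omega\in\Omega'.
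\]
Finally, let $\alpha$ generate $L$ over $\Q_p$, and let $\beta\in L^\times$ satisfy $|\beta|<|\sigma\alpha-\alpha|$ for every $\sigma\ne1$ in $\Gal(L/\Q_p)$.

\begin{prop}\label{p:realization}
There is $D$, depending only on these data, with the following property. For every sequence $(\omega_n)_{n\ge0}$ in $\Omega'\cup\{\emptyset\}$ there is $P\in\Q_p[z]$ of degree at most $D$ such that the map
\[
f(z):=\beta^{-1}(P(\alpha+\beta z)-\alpha)
\]
satisfies the following for every $n\ge0$, for some integers $k_n,l_n\ge1$, series $C_n\in\cO\langle z\rangle$, and points $h_n,y_n\in\cO$.
\begin{enumerate}
\item On $B(0,1)$ we have $f^{k_{n+1}}(d^{n+1}z)=d^nC_n(z)$, and $C_n(z)=C_n(0)+A_nz^d+O(d^2)$ with $A_n\in1+p^2\cO$.
\item For each $\omega\in\Omega$, the map $f^{l_n}$ has slope $\theta_\omega$ up to $|p|$ on $B(d^n\omega,|d^np^2|)$.
\item We have $h_n\in B(\omega_*,|p|^2)$, $C_n(h_{n+1})=h_n$, and $f^{l_n}(d^nh_n)=y_0$.
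\item If $\omega_n=\emptyset$, then $y_n=dy_{n+1}$. Otherwise, $y_n\in B(\omega_n,|p|^2)$ and $f^{l_n}(d^ny_n)=d^{n+1}y_{n+1}$.
\item The point $0$ is a recurrent critical point of $f$ of local degree $d$, and it is in the Julia set.
\end{enumerate}
\end{prop}

The proof is in \S\ref{ss:proof-realization}, after the inductive step.

\subsection{Normal systems}
A parameter $u\in U:=\cO^{2d+1}$ encodes the quantities
\[
a\in1+p^2\cO,\qquad w,y\in\cO,\qquad h_\omega\in\omega+p^2\cO,\quad\tau_\omega\in1+p^2\cO\quad(\omega\in\Omega).
\]
Namely, the coordinates of $u$ are $(a-1)/p^2$, $w$, $y$, $(h_\omega-\omega)/p^2$, and $(\tau_\omega-1)/p^2$. Put $v:=h_1+d^dw$. A \emph{normal system} is a family, parametrized by $u$, of analytic maps $F$ on $B(0,|d|)$ and $H_\omega$ on $B(\omega,|p|^2)$, for $\omega\in\Omega$, such that
\begin{align}
F(dz)&=v+d^{d-1}az^d(1+zO(d^2)),\label{e:F}\\
H_\omega(h_\omega+p^2z)&=\theta_\omega\tau_\omega p^2z(1+zO(p)).\label{e:H}
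\end{align}
Each $H_\omega$ has slope $\theta_\omega$ up to $|p|$. The map $F$ takes values in the domain of $H_1$, so we can define
\[
C(z):=H_1(F(dz))\quad\text{for }z\in B(0,1).
\]
The quantities encoded by a second parameter $\wh u$ carry a hat.

\begin{lemm}\label{l:renormalization}
For every normal system and every $\omega'\in\Omega'\cup\{\emptyset\}$, there is a $1$-Lipschitz map $\phi\colon U\to U$ such that the following hold after the substitution $u=\phi(\wh u)$.
\begin{enumerate}
\item $C(z)=d\wh v+\wh az^d(1+zO(d^2))$, and $C(\wh h_\omega)=h_\omega$ for every $\omega\in\Omega$.
\item $C$ maps each ball $B(\omega,|p|^2)$ into itself, and the maps $\wh F:=d^{-1}C$ and $\wh H_\omega:=d^{-1}H_\omega\circ C$ form a normal system with parameter $\wh u$.
\item If $\omega'=\emptyset$, then $y=d\wh y$. Otherwise, $y\in B(\omega',|p|^2)$ and $H_{\omega'}(y)=d\wh y$.
\end{enumerate}
\end{lemm}

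\begin{proof}
By \eqref{e:H} and the choice of $\theta_1$, we have $H_1(h_1+d^{d-1}z)=\tau_1z+z^2O(d^2)$. By \eqref{e:F}, the series $C(z)$ is obtained by evaluating this at $dw+az^d(1+zO(d^2))$. Therefore $C\in\cA$, and there is $A\in\cA_0$ such that
\begin{equation}\label{e:C}
C(z)=C(0)+Az^d(1+zO(d^2)),\quad C(0)=d(\tau_1w+O(d^2)),\quad A=a\tau_1+O(d^2).
\end{equation}
In particular, $C(z)=Az^d+O(d)$ and $C'(z)=d(Az^{d-1}+O(d))$.

Regard $u$ and $\wh u$ as independent, and let $O(\cdot)$ refer to the parameter space $U\times U$. We solve for $u$ the condition in item~3 together with the equations
\begin{equation}\label{e:system}
C(0)=d\wh v,\qquad C(\wh h_\omega)=h_\omega,\qquad\tau_\omega C'(\wh h_\omega)=d\wh\tau_\omega,\qquad A=\wh a.
\end{equation}
Since $\wh v$ and $\tau_1$ are $1+O(p^2)$, the first equation has the form
\begin{equation}\label{e:w}
w=1+O(p).
\end{equation}
Using the last equation to write $\wh a$ in place of $A$, the second and third become
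\begin{equation}\label{e:htau}
h_\omega=\wh a\,\wh h_\omega^{\,d}+O(d),\qquad\tau_\omega=\frac{\wh\tau_\omega}{\wh a\,\wh h_\omega^{\,d-1}}+O(d).
\end{equation}
The last equation reads $a=(\wh a+O(d^2))/\tau_1$. Replacing $\tau_1$ here by its expression in \eqref{e:htau}, it becomes
\begin{equation}\label{e:a}
a=\frac{\wh a^{\,2}\,\wh h_1^{\,d-1}}{\wh\tau_1}+O(d).
\end{equation}
These substitutions are reversible, so \eqref{e:w}--\eqref{e:a} are equivalent to \eqref{e:system}.

For $\omega'=\emptyset$, the condition in item~3 has the form $y=O(d)$. For $\omega'\in\Omega'$, we have $d\wh y/(\theta_{\omega'}\tau_{\omega'}p^2)=O(1)$, so we can invert \eqref{e:H} and the condition takes the form $y=\omega'+O(p^2)$.

Because $\omega^{d-1}=1$, the explicit terms in \eqref{e:htau} and \eqref{e:a} are $\omega+O(p^2)$, $1+O(p^2)$, and $1+O(p^2)$, respectively, and they depend only on $\wh u$. Moreover, $d/p^2$ is divisible by $p$. So, written in the coordinates of $u$, our system is of the type in Lemma~\ref{l:fixed}. Let $\phi$ be its solution, and substitute $u=\phi(\wh u)$.

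Items~1 and~3 now hold, and item~1 implies that $\wh F$ satisfies \eqref{e:F}. For $2\le i\le d$, the integer $\binom di p^{2i}$ is divisible by $dp^3$. Hence, by \eqref{e:C} and \eqref{e:system},
\[
C(\wh h_\omega+p^2z)=h_\omega+C'(\wh h_\omega)p^2z+z^2O(dp^3)=h_\omega+p^2\cdot d\,\frac{\wh\tau_\omega}{\tau_\omega}\,z(1+zO(p)).
\]
Thus $C$ maps $B(\omega,|p|^2)$ into itself, and composing with \eqref{e:H} gives
\[
\wh H_\omega(\wh h_\omega+p^2z)=\theta_\omega\wh\tau_\omega p^2z(1+zO(p)).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:realization}}\label{ss:proof-realization}
The balls $B(0,|d|)$ and $B(\omega,|p|^2)$, for $\omega\in\Omega$, are pairwise disjoint subsets of $B(0,1)$, and the Galois conjugates of $B(\alpha,|\beta|)$ are pairwise disjoint. So Lemma~\ref{l:runge} applies to the images of these balls by $z\mapsto\alpha+\beta z$, with centers $\alpha$ and $\alpha+\beta h_\omega$. With $M=d+1$ and $\epsilon$ small, it provides a family $(P_u)$ in $\Q_p[z]$, of bounded degree, whose conjugate $f_u(z):=\beta^{-1}(P_u(\alpha+\beta z)-\alpha)$ has the following property: the restrictions
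\[
F_0:=f_u,\qquad H_{\omega,0}:=f_u\quad(\omega\ne\omega_*),\qquad H_{\omega_*,0}:=f_u-y
\]
form a normal system. This family does not depend on $(\omega_n)$.

Apply Lemma~\ref{l:renormalization} repeatedly, with $\omega'=\omega_n$ at step $n$. This gives maps $\phi_n$, normal systems $(F_n,(H_{\omega,n})_\omega)$, and their associated maps $C_n$. Since $U$ is compact and each $\phi_n$ is continuous, there is a sequence $(u_n)_{n\ge0}$ in $U$ with $u_n=\phi_n(u_{n+1})$ for every $n$. Put $P:=P_{u_0}$, evaluate the $n$-th system at $u_n$, and let $h_n$ and $y_n$ be the values of $h_{\omega_*}$ and $y$ at $u_n$.

Define $k_0:=l_0:=1$, $k_{n+1}:=k_n+l_n$, and $l_{n+1}:=l_n+k_{n+1}$. We claim that, on the domains of $F_n$ and $H_{\omega,n}$, respectively,
\[
f^{k_n}(d^nz)=d^nF_n(z),\qquad
f^{l_n}(d^nz)=\begin{cases}d^nH_{\omega,n}(z)&\text{if }\omega\ne\omega_*;\\ d^nH_{\omega,n}(z)+y_0&\text{if }\omega=\omega_*.\end{cases}
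\]
This is clear for $n=0$. If it holds for $n$, then for every $z\in B(0,1)$,
\[
f^{k_{n+1}}(d^{n+1}z)=d^nH_{1,n}(F_n(dz))=d^nC_n(z).
\]
This is the first identity for $n+1$, and applying $f^{l_n}$ gives the second. Items~1--4 now follow from \eqref{e:H} and Lemma~\ref{l:renormalization}.

By \eqref{e:F} the local degree of $f$ at $0$ is $d$, and $f^{k_{n+1}}(0)=d^nC_n(0)\to0$. The map $H_{1,n}$ multiplies distances by $|\theta_1|>1$, and its image $B(0,|\theta_1p^2|)$ contains its domain. So it has a repelling fixed point. Thus repelling periodic points of $f$ accumulate on $0$, which proves item~5.\qed

\section{Computing the diameter of a wandering domain}\label{s:diameter}
This section proves the Main Theorem for $k=\Q_p$.

\subsection{Digits and slopes}
Put
\[
q:=p^2,\qquad\nu:=\frac1{p^2(p-1)},\qquad e:=\frac{2q}\nu,\qquad I:=\Bigl(\frac{3\nu}2,2\nu\Bigr],\qquad S:=(\nu,2\nu)\cap\frac1e\Z .
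\]
Then $e$ is an integer and $S$ has $2q-1$ elements. Let $L\subset K$ be a finite Galois extension of $\Q_p$ containing $\Omega$ and an $e$-th root $\pi$ of $p$. For $s\in S$ define
\[
\xi_s:=1+\pi^{es},\qquad\Delta_s:=\frac{\xi_s^d-1}d.
\]

\begin{lemm}\label{l:digits}
The following properties hold.
\begin{enumerate}
\item For each $R\in I$ there is $s\in S$ with $q(R-s)\in I$.
\item For $R\in[\nu,2\nu]$ and $|x|=1$, the map $z^d$ sends $B(x,|p|^R)$ onto $B(x^d,|d||p|^{qR-2})$.
\item For $s\in S$, we have $|\Delta_s|=|p|^{qs-2}$ and $1<|\Delta_s|<|p|^{-2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The condition in item~1 says that $s$ lies in $[R-2\nu/q,\,R-3\nu/(2q))$. This interval has length $1/e$, and it is contained in $(\nu,2\nu)$ because $q\ge4$.

For $1\le i\le d$ we have $|\binom di|=|d/i|$. So the maximum over $i$ of $|\binom di||p|^{iR}$ is attained at a power $i=p^l$, where the value is $|d||p|^{p^lR-l}$. The exponent $p^lR-l$ has increments $p^l(p-1)R-1$. For $R\in[\nu,2\nu]$ these are nonpositive when $l\le1$ and nonnegative when $l\ge2$, and for $R\in(\nu,2\nu)$ they are nonzero. Hence the maximum is attained at $i=q$, and only there if $R\in(\nu,2\nu)$. This gives item~2 and the equality in item~3. The inequalities follow from $0<qs<2$.
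\end{proof}

Let $\Gamma$ be the set of quotients $\xi_{s'}/\Delta_s$ with $s,s'\in S$. Its elements satisfy $|p|^2<|\gamma|<1$. Let $\Theta$ be the set of quotients $\gamma/\gamma'$ with $\gamma\in\Gamma$ and $\gamma'\in\Gamma\cup\{1\}$. It has at most $(2q)^4\le d-3$ elements, all of norm between $|p|^2$ and $|p|^{-2}$. We choose the slopes $(\theta_\omega)_{\omega\in\Omega'}$ of Section~\ref{s:realization} so that they take all the values in $\Theta$.

\subsection{Proof of the Main Theorem for \texorpdfstring{$\Q_p$}{Qp}}
Let $R_0\in I$. By Lemma~\ref{l:digits}(1), we can choose $s_j\in S$ recursively so that $R_{j+1}:=q(R_j-s_j)\in I$. Put $\gamma_{-1}:=1$ and, for $j\ge0$,
\[
\gamma_j:=\xi_{s_{j+1}}/\Delta_{s_j},\qquad x_j:=d^{2j+1}\omega_*\xi_{s_j}.
\]
For $j\ge0$, choose $\omega_{2j+2}\in\Omega'$ with slope $\gamma_j/\gamma_{j-1}$. Put $\omega_n:=\emptyset$ if $n$ is zero or odd. Let $P$ and $f$ be given by Proposition~\ref{p:realization}, to which the item numbers below refer.

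We verify \eqref{e:criterion} for $f$, with $c=0$ and $\lambda=|p|$. Fix $j$ and $R\in[s_j,R_j]$, and put $n:=2j$, $s:=s_j$, and $R':=q(R-s)$. Then $0\le R'\le2\nu<1$. We use the notation $\langle x,\delta\rangle$ with $\varepsilon:=|p|^{R'}\ge|p|$.

\smallskip\noindent\textbf{1.} \emph{The wild passage.}
Since $|d|^2<|d||p|^{qR-2}$, item~1 and Lemma~\ref{l:digits} show that $C_n$ maps $B(\omega_*\xi_s,|p|^R)$ onto a ball of radius
\[
|d||p|^{qR-2}=\varepsilon|d\Delta_s|.
\]
By item~3, $h_{n+1}=\omega_*(1+O(p^2))$, so $h_{n+1}^d=\omega_*+O(dp^2)$. Using $C_n(h_{n+1})=h_n$ and $|\Delta_s|>1$,
\[
C_n(\omega_*\xi_s)-h_n=A_n(\omega_*\xi_s^d-h_{n+1}^d)+O(d^2)=d\omega_*\Delta_s(1+O(p)).
\]
Therefore
\[
f^{k_{n+1}}(B_j(R))=\langle d^nh_n,\ d^{n+1}\omega_*\Delta_s\rangle .
\]

\smallskip\noindent\textbf{2.} \emph{Reaching the auxiliary orbit.}
We have $|d\Delta_s|\le|p|^2$. So, by items~2 and~3 and by \eqref{e:transport}, the map $f^{l_n}$ sends this ball onto $\langle y_0,\delta\rangle$, where
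\[
\delta:=d^{n+3}\omega_*\Delta_s.
\]
By item~4, $y_0=d^2y_2$.

\smallskip\noindent\textbf{3.} \emph{Following the auxiliary orbit.}
For $0\le i\le j$ we have
\[
|\gamma_{i-1}\delta|\le|d|^{2j+2}|d\Delta_s|\le|d^{2i+2}p^2|.
\]
So, by items~2 and~4 and by \eqref{e:transport}, the map $f^{l_{2i+2}}$ sends $\langle d^{2i+2}y_{2i+2},\gamma_{i-1}\delta\rangle$ onto
\[
\langle d^{2i+3}y_{2i+3},\gamma_i\delta\rangle=\langle d^{2i+4}y_{2i+4},\gamma_i\delta\rangle .
\]
After the step $i=j$ we reach $\langle d^{2j+4}y_{2j+4},\gamma_j\delta\rangle$. Now $\gamma_j\delta=x_{j+1}$ and $|d^{2j+4}y_{2j+4}|\le|d||x_{j+1}|\le\varepsilon|x_{j+1}|$. So this ball is $B_{j+1}(R')$. The number of iterations does not depend on $R$, and \eqref{e:criterion} is proved.

\smallskip
By item~5 and Lemma~\ref{l:criterion}, $B(x_0,|d||p|^{R_0})$ is a component of $\cK(f)$, and a sequence of its iterates converges to $0$. Hence $P$ has the required properties with $c=\alpha$ and $r=|\beta d||p|^{R_0}$.

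It remains to reach every $r$. Fix a large $m$ and let $\beta$ range over the elements $p^m\pi^i$ with $0\le i<e$. This requires only finitely many degree bounds. Since the length of $I$ is at least $1/e$, the numbers $\log_{|p|}(|\beta d||p|^{R_0})$ represent every class of $\R/\Z$. Conjugating $P$ by multiplication by a power of $p$ preserves $\Q_p[z]$, and completes the proof.\qed

\section{Local fields of positive characteristic}\label{s:charp}
This section proves the Main Theorem for $k=\Fpt$. Put $d:=p^3$, and use \S\ref{ss:families} with $L=k$ and $U=\cO^3$.

\subsection{The family}
The balls $B(0,|t|)$, $B(1,|t|^2)$, and $B(1+t,|t|^2)$ are pairwise disjoint. Lemma~\ref{l:runge} gives a family $P=P_u$ in $k[z]$, of bounded degree, such that
\begin{gather*}
P(tz)=z+z^2O(t^3),\qquad P(1+t^2z)=(1+tu_1)t^2z+z^2O(t^3),\\
P(1+t+t^2z)=tu_2+(1+tu_3)t^{2d}z^d+z^{2d}O(t^{2d}).
\end{gather*}
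The operator $\varphi(z)\mapsto P(\varphi(tz))$ preserves $z+z^2t^3\cA$ and contracts it by $|t|$. Its fixed point $\varphi$ is an isometry of $B(0,1)$ that preserves each of the three balls. On these balls put $g:=\varphi^{-1}\circ P\circ\varphi$, and define
\[
\eta:=\varphi^{-1}(1)=1+O(t^3),\quad c:=\varphi^{-1}(1+t)=1+t+O(t^3),\quad v:=\varphi^{-1}(tu_2)=tu_2+O(t^3).
\]
Then $g(z)=z/t$ on $B(0,|t|)$, and there are $\kappa=1+tu_1+O(t^3)$ and $A=1+tu_3+O(t^3)$ in $\cA_0$ such that
\begin{align}
g(\eta+t^2z)&=\kappa t^2z(1+zO(t)),\label{e:eta}\\
g(c+t^2z)&=v+At^{2d}z^d(1+z^dO(1)).\label{e:c}
\end{align}
For \eqref{e:c} we used that the $d$-th power of $\varphi'(c)z+z^2O(1)$ is $\varphi'(c)^dz^d+z^{2d}O(1)$ in characteristic $p$. Let $T\colon B(0,|t|^2)\to B(\eta,|t|^2)$ be the inverse of the map in \eqref{e:eta}.

\subsection{The choice of the parameter}
Let $N$ be a large integer, put $N_j:=2^jN$, and let $R_0\in(2N,2N+1]$. Put $n_0:=(d-2)N$, and define integers $n_{j+1}$ recursively by the condition
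\[
R_{j+1}:=dR_j-n_{j+1}\in(2N_{j+1},2N_{j+1}+1].
\]
Then $|n_j-(d-2)N_j|\le d$. Put $S_{-1}:=0$ and, for $j\ge0$,
\[
S_j:=dn_j+n_{j+1},\qquad E_j:=dn_j-S_{j-1},\qquad m_j:=S_j-S_{j-1}=E_j+n_{j+1}.
\]
We have $E_0=dn_0$ and $E_j=(d-1)n_j-dn_{j-1}$ for $j\ge1$. In both cases $E_j\ge\frac12(d-2)^2N_j-2d^2$. Since $d\ge8$, we have $\frac12(d-2)^2>2d$. So we can fix $N$, depending only on $d$, such that for every $j$,
\begin{equation}\label{e:growth}
m_j>E_j\ge dR_j+2\quad\text{and}\quad n_j\ge R_j+3.
\end{equation}

The maps $y\mapsto t^{m_j}T(y)$ are contractions of $B(0,|t|^2)$. Taking limits of their compositions gives elements $y_j\in t^{m_j}\cA_0$ with $y_j=t^{m_j}T(y_{j+1})$. By \eqref{e:eta},
\[
\kappa_j:=g'(T(y_{j+1}))/\kappa=1+O(t^{m_{j+1}-1}),
\]
so the product $\Pi:=\prod_{j\ge0}\kappa_j$ converges and is $1+O(t^2)$. The equations
\begin{equation}\label{e:three}
\kappa=1,\qquad v=y_0,\qquad A\Pi\eta^d=c
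\end{equation}
have the form $u_1=O(t)$, $u_2=O(t)$, and $u_3=1+O(t)$. They have a solution by Lemma~\ref{l:fixed}, and we fix it from now on.

The orbit of $v=g(c)$ stays in $B(0,|t|)\cup B(\eta,|t|^2)$, so $c$ is nonrecurrent. For $\rho\le|t|^2$, the map $g^{m_i+1}$ sends $B(y_i,|t|^{m_i}\rho)$ onto $B(y_{i+1},\rho)$. Hence, for every $j$, an iterate of $B(v,|t|^{S_j})$ is $B(y_j,|t|^{m_j})$, which contains the repelling fixed point $0$. So $\varphi(v)$ is in the Julia set of $P$, and so is the critical point $\varphi(c)$, whose local degree is $d$.

\subsection{Proof of the Main Theorem for \texorpdfstring{$\Fpt$}{Fp((t))}}
Put $x_j:=c+t^{n_j}\eta$ and $s_j:=n_{j+1}/d$. Since $\varphi$ is an isometry, it suffices to verify \eqref{e:criterion} for $g$, with $q=d$ and $\lambda=|t|$. Fix $j$ and $R\in[s_j,R_j]$, and use the notation $\langle x,\delta\rangle$ with $\varepsilon:=|t|^{dR}$. For $i\le j$ put
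\[
\delta_i:=A\eta^d\kappa_0\cdots\kappa_{i-1}\,t^{dn_j-S_{i-1}}.
\]

On $B_j(R)$, the error term in \eqref{e:c} has relative size at most $|t|^{d(n_j-2)}$, which is less than $\varepsilon$ by \eqref{e:growth}. Hence $g(B_j(R))=\langle y_0,\delta_0\rangle$.

Let $i<j$. The linear map $g^{m_i}$ sends $\langle y_i,\delta_i\rangle$ onto $\langle T(y_{i+1}),\delta_i/t^{m_i}\rangle$, and $|\delta_i/t^{m_i}|\le|t|^{E_j}$. By \eqref{e:eta} and $\kappa=1$, the map $g$ has slope $\kappa_i$ up to $|t|^{E_j-1}\le\varepsilon$ on $B(T(y_{i+1}),|t|^{E_j})$. So, by \eqref{e:transport}, the next iterate is $\langle y_{i+1},\delta_{i+1}\rangle$.

In this way we reach $\langle y_j,\delta_j\rangle$. By \eqref{e:three}, $\delta_j=t^{E_j}c/\prod_{i\ge j}\kappa_i$, and by \eqref{e:growth} the last product is within $\varepsilon$ of $1$. So this ball is $\langle y_j,t^{E_j}c\rangle$. It is contained in $B(0,|t|^{E_j})$, and $g^{E_j}$ sends it onto
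\[
B\bigl(c+t^{n_{j+1}}T(y_{j+1}),|t|^{dR}\bigr).
\]
As $|T(y_{j+1})-\eta|\le|t|^{m_{j+1}}\le|t|^{dR}$, this is $B(x_{j+1},|t|^{dR})=B_{j+1}(d(R-s_j))$. This proves \eqref{e:criterion}.

Since $R_j/d^j\to0$, Lemma~\ref{l:criterion} gives the Main Theorem for $r=|t|^{n_0+R_0}$. The number $R_0$ is arbitrary in an interval of length $1$, so conjugating $P$ by multiplication by a power of $t$ yields every $r$.\qed

\section{Residue characteristic zero}\label{s:tame}
This section proves Proposition~\ref{p:tame}. Here $o(1)$ stands for a power series in $\lambda$ and $z$ that converges on the closed unit bidisk of $K$ and has Gauss norm less than $1$.

\subsection{Renormalization}
Let $\mu,\mu'\in K^\times$ have norm less than $1$. A \emph{pair of size $(\mu,\mu')$} is a family, parametrized by $\lambda\in B(0,1)$, of maps $F$ on $B(0,|\mu|)$ and $G$ on $B(h,|\mu'|)$ such that
\[
F(\mu z)=v+z^3(1+o(1)),\qquad G(h+\mu'z)=z(1+o(1)).
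\]
Here $v=\lambda+o(1)$ and $h=h^0+o(1)$ do not depend on $z$, and $h^0$ is a constant of norm $1$. Both maps have image $B(0,1)$, and the domain of $G$ lies in the unit circle.

\begin{lemm}\label{l:tame}
Let $(F,G)$ be a pair of size $(\mu,\mu')$, let $a\ge1$ be an integer, and let $\wh\mu$ be a cube root of $\mu(\mu')^a$. There is $\lambda_0\in B(0,1)$ such that, after the substitution $\lambda=\lambda_0+\wh\mu^3\wh\lambda$, the map $F$ sends $B(0,|\mu\wh\mu|)$ into the domain of $G^a$, and suitable restrictions of
\[
\wh F(z):=\mu^{-1}G^a(F(\mu z))\quad\text{and}\quad\wh G(z):=\mu^{-1}F(\mu z)
\]
form a pair with parameter $\wh\lambda$, of size $(\wh\mu,\wh\mu')$ with $|\wh\mu'|=|\mu|$.
\end{lemm}

\begin{proof}
The inverse of $G$ has the form $h+\mu'z(1+o(1))$. So the inverse of $G^a$ has the form $h_a+(\mu')^az(1+o(1))$, with $h_a=h^0+o(1)$ independent of $z$. The function $v-h_a=\lambda-h^0+o(1)$ has a zero $\lambda_0$, and $|\lambda_0|=1$. After the substitution,
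\[
v-h_a=\wh\mu^3(\wh\lambda+o(1))\quad\text{and}\quad F(\mu\wh\mu z)=v+\wh\mu^3z^3(1+o(1)).
\]
Thus $F(\mu\wh\mu z)$ is in the domain $B(h_a,|\mu'|^a)$ of $G^a$, and $\wh F(\wh\mu z)=\wh v+z^3(1+o(1))$ with $\wh v=\wh\lambda+o(1)$.

After the substitution we also have $F(\mu z)=z^3+\lambda_0+o(1)$. Let $b$ be a cube root of $-\lambda_0$. Since $|3|=1$, Hensel's lemma gives a zero $\wh h=b+o(1)$ of $F(\mu z)$ that is analytic in $\wh\lambda$. With $\wh\mu':=\mu/(3b^2)$, Taylor's formula yields $\wh G(\wh h+\wh\mu'z)=z(1+o(1))$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:tame}}
Let $\mu_0$ be a cube root of $1/A$, and put $\mu_0':=-1/A$. Then
\[
f(\mu_0z)=\lambda+z^3(1-\mu_0z),\qquad f(1+\mu_0'z)=\lambda+z(1+\mu_0'z)^3.
\]
So the restrictions of $f$ to $B(0,|\mu_0|)$ and $B(1,|\mu_0'|)$ form a pair of size $(\mu_0,\mu_0')$, with $h$ the zero of $f$ in the second ball. Applying Lemma~\ref{l:tame} with integers $a_0,a_1,\dots$ gives pairs $(F_n,G_n)$ of sizes $(\mu_n,\mu_n')$, defined over a decreasing sequence of balls of parameters. The numbers $m_n:=-\log|\mu_n|$ and $m_{-1}:=\log|A|=3m_0$ satisfy
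\[
3m_{n+1}=m_n+a_nm_{n-1}.
\]
Put $\Sigma_n:=(m_0+\dots+m_n)+2m_n+m_{n-1}$. Then
\[
\Sigma_0=2\log|A|\le-\log r\quad\text{and}\quad\Sigma_{n+1}=\Sigma_n+(a_n-1)m_{n-1}.
\]
Recursively, let $a_n\ge1$ be the largest integer for which $\Sigma_{n+1}\le-\log r$. Then $\sum_nm_n$ converges, so $m_n\to0$. Since $0\le-\log r-\Sigma_{n+1}<m_{n-1}$, it follows that $\sum_{n\ge0}m_n=-\log r$. That is, $r_n:=|\mu_0\cdots\mu_{n-1}|$ strictly decreases to $r$.

As $K$ is spherically complete, some $\lambda$ belongs to all the balls of parameters. For this $\lambda$, the map $F_n$, rescaled by $\mu_0\cdots\mu_{n-1}$, is an iterate $f^{k_n}$ with $k_n\to\infty$. It sends $B(0,r_{n+1})$ onto $B(0,r_n)$, and $B(0,r_{n+2})$ into $\{|z|=r_n\}$. So $f^{k_n}(B(0,r))$ lies in this circle, and $B(0,r)\subseteq\cK(f)$.

Every larger ball contains some $B(0,r_n)$, which has $B(0,1)$ as an iterate. Finally, $f(B(0,1))=B(0,|A|)$, and every point of norm greater than $1$ escapes. Hence $B(0,r)$ is a component of $\cK(f)$.\qed

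\end{document}
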